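\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\Ot}{\mathcal O}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Power-law equations above the compactness exponent]{Leray--Hopf solutions to power-law equations above the compactness exponent: non-uniqueness and anomalous dissipation}
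\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study unforced shear-thinning fluids with power index $r$ on the torus $\T^d$. Leray--Hopf solutions are known to exist for $r>\frac{2d}{d+2}$ and to be non-unique for $r<\frac{2d}{d+2}$. We prove that non-uniqueness continues into the existence range, up to an explicit exponent $r_*>\frac{2d}{d+2}$. For a dense set of initial data in $L^2$ we construct infinitely many Leray--Hopf solutions, all with strict energy inequality. In three dimensions the threshold $\frac65$ is raised to $\frac{60}{47}$ when the viscosity at rest is finite, and to $\frac54$ for the pure power law. In two dimensions, with finite viscosity at rest, the result holds for $1<r<\frac{18}{17}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with an incompressible shear-thinning fluid on $\T^d$, $d\geq2$, without external force:
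\begin{equation}\label{pl}
\begin{aligned}
\partial_tu+\dv(u\otimes u)-\dv\cA(Du)+\nabla\pi&=0,\\
\dv u&=0,\\
u(0)&=u_0 .
\end{aligned}
\end{equation}
Here $\pi$ is the pressure, $Du$ is the symmetric part of $\nabla u$, and
\begin{equation}\label{law}
\cA(F)=(\nu_0+\nu_1|F|)^{r-2}F,\qquad \nu_0\geq0,\quad \nu_1>0,\quad 1<r<2 .
\end{equation}
For $\nu_0=0$ this is the law of Ostwald and de Waele. For $\nu_0>0$ the viscosity stays finite at rest, as in the Carreau-type models used for polymers.

A \emph{weak solution} on $[0,T]$ is a field $u\in L^\infty(0,T;L^2_\sigma)\cap L^r(0,T;W^{1,r})$ which satisfies \eqref{pl}, initial condition included, against smooth divergence-free test fields. It is a \emph{Leray--Hopf solution} if
\begin{equation}\label{ei}
\|u(t)\|_{L^2}^2+2\int_{t'}^t\int_{\T^d}\cA(Du):Du\leq\|u(t')\|_{L^2}^2
\end{equation}
holds for $t'=0$ and almost every $t$.

The existence theory goes back to Ladyzhenskaya \cite{Lad}, who treated $r\geq\frac{3d+2}{d+2}$; see \cite{MNRR} for uniqueness results in that range. Wolf \cite{W} reached $r>\frac{2d+2}{d+2}$. Diening, R\r{u}\v{z}i\v{c}ka and Wolf \cite{DRW} reached $r>\frac{2d}{d+2}$, which is exactly the range where $W^{1,r}$ embeds compactly into $L^2$. On the torus, Lienstromberg, Schiffer and Schubert \cite{LSS} proved that for $r>\frac{2d}{d+2}$ every $u_0\in L^2_\sigma$ has a global Leray--Hopf solution.

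On the other side of this exponent, Burczak, Modena and Sz\'ekelyhidi \cite{BMS} proved non-uniqueness of Leray--Hopf solutions for $1<r<\frac{2d}{d+2}$. This range is empty when $d=2$. For $r<\frac{3d+2}{d+2}$ they also constructed non-unique distributional solutions, but the gradients of these are controlled only in $L^p$ with $p<\frac{2d}{d+2}$. The same restriction appears in the stochastic results of L\"u and Zhu \cite{LZ} and Berkemeier \cite{Ber}.

The ranges of existence by compactness and of non-uniqueness therefore meet at $\frac{2d}{d+2}$ without overlapping. It is natural to ask whether the Leray--Hopf solutions of a shear-thinning fluid become unique, or at least satisfy the energy equality, once $r$ exceeds this value. To our knowledge this was open. We show that both properties fail on an explicit interval above $\frac{2d}{d+2}$.

\subsection{Main result}
Let
\[
r_2=\frac{18}{17},\qquad r_d=\frac{2d(3d+1)}{3d^2+6d+2}\quad(d\geq3),\qquad
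r_*=\begin{cases}r_d,&\nu_0>0,\\ \min\{r_d,\frac{2d-1}{d+1}\},&\nu_0=0.\end{cases}
\]
Then $r_*>\frac{2d}{d+2}$, except in the case $d=2$, $\nu_0=0$.

\begin{theorem}\label{thm}
Let $d\geq2$ and $1<r<r_*$. There is $p>\max\{r,\frac{2d}{d+2}\}$ with the following property. For every smooth $v_0\in L^2_\sigma$ and all $\varepsilon,M>0$ there exist $T>0$ and $u_0\in L^2_\sigma\cap W^{1,p}$ such that, for every $M$-Lipschitz function $e:[0,T]\to\R$ with $e(0)=\|u_0\|_{L^2}^2$, the system \eqref{pl} has a weak solution $u\in C([0,T];L^2_\sigma\cap W^{1,p})$ with
\[
\|u(t)\|_{L^2}^2=e(t),\qquad \|u(t)-v_0\|_{W^{1,p}}\leq\varepsilon\qquad\text{for all }t\in[0,T].
\]
\end{theorem}

Steep energy profiles give the following consequence.

\begin{corollary}\label{cor}
Let $d\geq2$ and $1<r<r_*$. For every $u_0$ in a dense subset of $L^2_\sigma$ there are $T>0$ and uncountably many Leray--Hopf solutions of \eqref{pl} on $[0,T]$. They belong to $C([0,T];L^2\cap W^{1,r})$ and satisfy \eqref{ei} with strict inequality for all $0\leq t'<t\leq T$. If $r>\frac{2d}{d+2}$, each of them extends to a global Leray--Hopf solution.
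\end{corollary}

The table lists the upper ends of the ranges of non-uniqueness in the Leray--Hopf class.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
&\text{\cite{BMS}}&\text{Corollary \ref{cor}, }\nu_0>0&\text{Corollary \ref{cor}, }\nu_0=0\\\hline
d=2&\text{none}&18/17&\text{none}\\
d=3&6/5&60/47&5/4\\
d=4&4/3&52/37&7/5
\end{array}
\]

\begin{remark}
We do not claim that $r_*$ is optimal. The paper says nothing about $r\geq r_*$, or about the pure power law in two dimensions. The proof of Theorem \ref{thm} uses only the bounds \eqref{Abd} below and $|\cA(F)|\lesssim|F|^{r-1}$. It therefore also covers the Carreau law $(1+|F|^2)^{(r-2)/2}F$ for $r<r_d$.
\end{remark}

We start from the scheme of L\"u and Zhu \cite{LZ}. There the intermittent jets of \cite{BCV} are carried to higher dimensions by a skew-symmetric potential, the nonlinear viscous stress is treated as an error, and each step uses only the past. A jet of energy $E$ and width $\delta$ has a gradient of size at least $E^{1/2}\delta^{d/p-1-d/2}$ in $L^p$. For $p>\frac{2d}{d+2}$ the width must therefore be tied to the energy, and there is no room for a periodic array of jets.

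Bru\`e, Colombo and Kumar \cite{BCK} found a way past this obstruction for the planar Euler equations. They use a single moving vortex as a source of momentum, replace the source by a wider one, and recover the stress as a time average. We borrow this mechanism. They also observe that their scheme cannot cross the threshold with jets, because the elongated shape of a jet costs too much in the gradient.

We avoid this loss by taking very small steps. The stress decreases in each step by a factor which is smaller than any power of the frequency, and the aspect ratio of the jets is just as small. Such steps are possible only if the stress is never treated as though it filled the torus at its finest scale. The main new ingredient is accordingly an inductive count, at every dyadic scale, of the balls needed to cover the error. One jet per scale visits only these balls. Two further ingredients are a nearly stationary block that fixes the energy, and a regularity estimate for $\cA(Du)$ that is better than the H\"older continuity of $\cA$ would give.

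\subsection{Further relevant literature}
Convex integration for fluids originates in the work of De Lellis and Sz\'ekelyhidi \cite{DS}. Its intermittent form is due to Buckmaster and Vicol \cite{BV}. Skew-symmetric potentials, concentration in time and jets of variable speed were used by Cheskidov and Luo \cite{CL1,CL2}. Stresses that are tracked at several frequencies appear in the work of Novack and Vicol \cite{NV}. The energy inequality was obtained from a steep kinetic energy profile by Colombo, De Lellis and De Rosa \cite{CDD}.

The solutions of \cite{BCK} lie in $C_tW^{1,p}(\T^2)$ for $p<1+\frac1{6500}$. Nguyen and Wang \cite{NW} adapted that construction to the three-dimensional Navier--Stokes equations and reached $p=\frac65+5\cdot10^{-5}$. Neither paper treats power-law fluids, and the solutions of \cite{NW} are not in the Leray--Hopf class. For the Navier--Stokes equations, non-uniqueness in that class has been obtained by methods other than convex integration: see \cite{ABC} for the forced problem and the preprints \cite{HWY,HQSZ} for the unforced one.

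\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s:not} fixes notation and Section \ref{s:jet} introduces the building blocks. Section \ref{s:con} states the iteration, deduces Theorem \ref{thm} and Corollary \ref{cor}, and then proves the iterative step. Appendix \ref{s:app} contains the estimates for Fourier multipliers and for $\cA$.

\section{Notations}\label{s:not}

Functions on $\T^d=\R^d/\Z^d$ are regarded as periodic functions on $\R^d$. A function with small support in $\R^d$ is identified with its periodization. The space $L^2_\sigma$ consists of the divergence-free fields in $L^2$ with mean zero, and $\PP$ is the orthogonal projection onto it. We write $(\dv F)_i=\partial_jF_{ij}$ and $\partial_\xi=\xi\cdot\nabla$. The symmetric antidivergence
\[
(\cR f)_{ij}=\Delta^{-1}(\partial_if_j+\partial_jf_i-\delta_{ij}\dv f)
\]
satisfies $\dv\cR f=f-\int f$. We fix a standard mollifier $\omega_s$ supported in $B(0,s)$.

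Norms are taken in space. Estimates for time-dependent fields hold uniformly in $t\in[0,T]$, or for almost every $t$ if they involve time derivatives. The symbols $\lesssim$ and $\simeq$ hide constants independent of the iteration index $q$ and of $T$. We write $A\preceq B$ if $A\leq Cq^CB$ for such a constant $C$.

A \emph{scale} is a number $s=2^{-i}$ with $i\geq0$ an integer. The largest power of $2$ not exceeding $x$ is denoted by $\lfloor x\rfloor_2$. For a smooth $f$ let
\[
f^*_{s,j}(x)=\sum_{i=0}^js^i\sup_{B(x,s)}|\nabla^if| .
\]
This quantity is nondecreasing in $s$. Since $s^i|\nabla^if(y)|\leq f^*_{s,j}$ on $B(y,s)$, we have
\begin{equation}\label{star}
f^*_{Cs,j}(x)\lesssim s^{-d}\int_{B(x,(C+1)s)}f^*_{s,j}.
\end{equation}
For $\Phi\geq0$ and an exponent $\vt\in(0,\frac d2)$, fixed in Section \ref{s:con}, set
\[
\|\Phi\|_{\cM}=\sup_{x,\ 0<\varrho\leq1}\varrho^{\vt-d}\int_{B(x,\varrho)}\Phi,\qquad
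\|\Phi\|_{(s)}=\int_{\T^d}\sup_{B(x,s)}\Phi\,dx .
\]
Averaging over balls of radius $s$ gives
\begin{equation}\label{dual}
\int\Phi\Psi\lesssim s^{-\vt}\|\Phi\|_{\cM}\|\Psi\|_{(s)},\qquad
\|\Psi\|_{L^\infty}\lesssim s^{-d}\|\Psi\|_{(s)},\qquad
\|\Psi\|_{\cM}\lesssim s^{\vt-d}\|\Psi\|_{(s)} .
\end{equation}

\section{Isolated intermittent jets}\label{s:jet}

We use single, non-periodized copies of jets like those in \cite[Section 3]{LZ}. Let $G\in\mathbb N$ and $\delta>0$ be such that $L=G^2\delta$ is small, and put $A=(L\delta^{d-1})^{-1/2}$. A \emph{tube} is a cylinder of length $CL$ and radius $C\delta$. We write $f=\Ot(B)$ if $f$ is supported in a tube and $|\nabla^jf|\leq C_jB\delta^{-j}$ for all $j\geq0$. Since $\vt\leq d-1$, this implies
\begin{equation}\label{tube}
\|f^*_{\delta,j}\|_{L^\infty}\lesssim B,\qquad \|f^*_{\delta,j}\|_{L^1}\lesssim BA^{-2},\qquad \|f^*_{\delta,j}\|_{\cM}\lesssim B\delta^\vt .
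\end{equation}

Fix smooth functions $\psi$ on $\R$ and $\phi_0$ on $\R^{d-1}$, supported in the unit balls. Put $\phi=\partial_1\phi_0$ and normalize so that $\int\psi^2=\int\phi^2=1$. For a unit vector $\xi$ let $z=x\cdot\xi$, and let $y$ be orthonormal coordinates on $\xi^\perp$ with first basis vector $\xi'$. Define
\[
\varphi_\xi=A\psi(z/L)\phi(y/\delta),\qquad
\Omega_\xi=\delta A\psi(z/L)\phi_0(y/\delta)\,(\xi\otimes\xi'-\xi'\otimes\xi).
\]
Then $\int\varphi_\xi^2=1$, the matrix $\Omega_\xi$ is skew-symmetric, and
\begin{equation}\label{jet}
\varphi_\xi=\Ot(A),\quad \Omega_\xi=\Ot(\delta A),\quad \partial_\xi\Omega_\xi=\Ot(AG^{-2}),\quad \dv\Omega_\xi-\varphi_\xi\xi=\Ot(AG^{-2}).
\end{equation}

A moving jet transports momentum. Let $X(t)=x_0+z(t)\xi$, and let $P(t)$ and $\alpha(t)$ satisfy $\alpha^2=\dot zP$. Put $W=\alpha\varphi_\xi(x-X)\xi$ and $m=\varphi_\xi^2(x-X)$. Then $\dv(W\otimes W)=\alpha^2\partial_\xi m\,\xi$ and $\partial_tm=-\dot z\,\partial_\xi m$, so
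\begin{equation}\label{mom}
\partial_t(Pm\xi)+\dv(W\otimes W)=\dot Pm\xi .
\end{equation}

The energy will be adjusted by a block that does not move. For $d=3$ one could use Gavrilov's flows \cite{Gav}. The following approximate version is elementary and works in all dimensions.

\begin{lemma}\label{fill}
There are a vector field $V=\Ot(A)$ with $\|V\|_{L^2}=1$, a skew-symmetric field $\Omega_0=\Ot(\delta A)$ and a matrix field $Y=\Ot(A^2G^{-2})$ such that
\[
\dv\Omega_0-V=\Ot(AG^{-2}),\qquad \PP\dv(V\otimes V)=\PP\dv Y .
\]
\end{lemma}

\begin{proof}
Take $0\neq f\in C_c^\infty((1,2))$ and put $g_i(\varrho)=\int_\varrho^\infty f(z)^iz\,dz$ for $i=1,2$. On an even-dimensional space let $J$ be a skew-symmetric matrix with $J^2=-\Id$. The field $v(y)=f(|y|)Jy$ satisfies
\[
v=-\dv(g_1(|y|)J),\qquad \dv(v\otimes v)=-f(|y|)^2y=\nabla g_2(|y|).
\]
If $d$ is even, let $V$ be a normalized sum of $G^2$ disjoint translates of $v(x/\delta)$ placed along a line, let $\Omega_0$ be the corresponding sum of potentials, and let $Y=0$.

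If $d$ is odd, write $x=(y,z)\in\R^{d-1}\times\R$, and rescale $f$ so that $\int g_2(|y|)\,dy=1$. Then $\phi^2-g_2(|\cdot|)=\dv Z$ for some $Z\in C_c^\infty(\R^{d-1};\R^{d-1})$. With a normalizing constant $c\simeq1$ set
\[
V=cA\psi(z/L)\big(\phi(y/\delta)e_d+v(y/\delta)\big),\qquad
\Omega_0=c\,\Omega_{e_d}-c\,\delta A\psi(z/L)g_1(|y|/\delta)J .
\]
The supports of $\phi$ and $v$ are disjoint. Suppressing the arguments, we get
\[
\dv(V\otimes V)=c^2A^2\big(\nabla(\psi^2g_2)+\partial_z(\psi^2)(\phi^2-g_2)e_d\big).
\]
Hence $Y=c^2A^2\delta\,\partial_z(\psi^2)\,e_d\otimes Z(y/\delta)$ has the required properties.
\end{proof}

\section{Construction of Leray--Hopf solutions}\label{s:con}

Put $\mathfrak p(k)=\frac{d(2k+1)}{(d+2)k+1}$. This function is decreasing and larger than $\frac{2d}{d+2}$. We first choose $k$ and $a$ such that
\begin{gather}
k\geq\frac{3d}2,\qquad r<\mathfrak p(k),\qquad \frac1{k-d}<a<1,\qquad a\leq\frac{d-1+\vt_0}{d+1},\quad\text{where }\vt_0=\frac{d^2}{2k+1-d},\label{ka}\\
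|\nabla^j\cA(F)|\lesssim|F|^{a-j}\qquad\text{for }F\neq0,\ j=0,1,2.\label{Abd}
\end{gather}
If $\nu_0>0$, then \eqref{Abd} holds for every $a\in[r-1,1]$. We take $(k,a)=(4,\frac{11}{21})$ for $d=2$ and $(k,a)=(\frac{3d}2,\frac d{d+1})$ for $d\geq3$. In both cases $\mathfrak p(k)=r_d$. If $\nu_0=0$, we take $a=r-1$ and $k$ slightly larger than $\max\{\frac{3d}2,d+\frac1a\}$. This is admissible because $1+a<\mathfrak p(d+\frac1a)$ is equivalent to
\[
((d+1)a+1)((d+1)a-d+2)<0,
\]
that is, to $r<\frac{2d-1}{d+1}$. Note that \eqref{Abd} implies $|\cA(F)-\cA(F')|\lesssim|F-F'|^a$.

Fix $p$ with $\max\{r,\frac{2d}{d+2}\}<p<\mathfrak p(k)$, and let $\eta=\frac d{2k+1}$ and $\zeta=k\eta$. Then
\[
\eta<\tfrac13,\qquad \eta+2\zeta=d,\qquad \mathfrak p(k)=\tfrac d{1+\zeta},\qquad \vt_0=\tfrac{d\eta}{1-\eta}<\zeta .
\]
Write $\beta=\frac\vt{d+\vt}$. At $\vt=\vt_0$ we have $\beta=\eta$ and $d-\zeta-(d+1)\beta=(k-d)\eta$. By \eqref{ka} we may therefore fix $\vt$ slightly larger than $\vt_0$ so that
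\begin{equation}\label{theta}
\eta<\beta,\qquad \vt<\zeta<\tfrac d2,\qquad a\big(d-\zeta-(d+1)\beta\big)>\beta,\qquad d+\vt-(d+1)a\geq1 .
\end{equation}

A small $\sigma>0$ and a large integer $n$ are fixed in Section \ref{s:par}. For $q\in\mathbb N$ define
\begin{gather*}
\Gamma_q=2^q,\qquad E_q=2^{-q(q-1)/2},\qquad U_q=E_q^{-k},\qquad
\ell_q=\big\lfloor(E_q\Gamma_q^{-1-2\sigma}U_q^{-2})^{1/d}\big\rfloor_2,\qquad s_q=\lfloor\ell_q^\beta\rfloor_2,\\
\tau_q(s)=\big\lfloor\Gamma_q^{-1-2\sigma}U_q^{-1}s\,(s/\ell_q)^\vt\big\rfloor_2,\qquad N_q(s)=\Gamma_q^{2+3\sigma}(s/\ell_q)^\vt .
\end{gather*}
Here $E_q$ bounds the stress, $U_q$ is the amplitude of the velocity and $\ell_q$ is the finest scale. The number $\tau_q(s)$ is the time step at scale $s$. We have $E_{q+1}=E_q/\Gamma_q$, and as $q\to\infty$,
\begin{equation}\label{asy}
\Gamma_q=\ell_q^{o(1)},\qquad E_q=\ell_q^{\eta+o(1)},\qquad U_q=\ell_q^{-\zeta+o(1)}.
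\end{equation}
There are $\lesssim q^2$ scales in $[\ell_{q+1},1]$.

\begin{definition}
A set $Z\subset[0,T]\times\T^d$ is \emph{$(q,s,\kappa)$-sparse} if, for every scale $s'\geq s$ and every interval $I$ of length $\tau_q(s')$, the set $\{x:(t,x)\in Z\text{ for some }t\in I\}$ can be covered by at most $\kappa N_q(s')$ balls of radius $s'$.

A \emph{$q$-expansion} of a field $f$ is a representation $f=\sum_sf^{[s]}$ over the scales $s\in[\ell_q,1]$, with pieces that are smooth in $x$ and measurable in $t$. It has \emph{sparsity at most $\kappa$} if $\{f^{[s]}\neq0\}$ is $(q,s,\kappa)$-sparse for each $s$. Its \emph{majorant} is $f^*=\sum_s(f^{[s]})^*_{s,j}$, where $j=n$ for velocities and $j=1$ for stresses. For velocities we also put
\[
\cV(f)=\sum_ss^{-1-a}\int_{\T^d}\big((f^{[s]})^*_{s,n}\big)^a .
\]
\end{definition}

Sparsity, majorants and $\cV$ are subadditive when expansions are added piece by piece. If $Z$ is $(q,s,\kappa)$-sparse and $s'\geq s$, then its spatial $Cs'$-neighbourhood is $(q,s',C'\kappa)$-sparse. Since $s_q^{d+\vt}\simeq\ell_q^\vt$,
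\begin{equation}\label{full}
\text{every set is }(q,s_q,C\Gamma_q^{-2})\text{-sparse}.
\end{equation}

At level $q$ we have a velocity $u_q$ with values in $L^2_\sigma$, Lipschitz in time with values in every $C^j$, and a symmetric stress $R_q$. They solve
\begin{equation}\label{rey}
\partial_tu_q+\PP\dv(u_q\otimes u_q+R_q-S_q)=0,\qquad S_q=\omega_{s_q}*\cA(Du_q).
\end{equation}
They come with $q$-expansions of sparsity at most $1$, and
\begin{gather}
\|u_q^*\|_{\cM}\leq\Gamma_q^\sigma U_q\ell_q^\vt,\qquad \|R_q^*\|_{L^1}\leq E_q,\label{H1}\\
\|u_q\|_{W^{1,p}}+\cV(u_q)\leq M_0-2^{-q},\label{H2}\\
q^3E_q\leq e(t)-\|u_q(t)\|_{L^2}^2\leq3q^3E_q.\label{H3}
\end{gather}

\begin{proposition}\label{prop}
Let $M,M_0>0$. There is $q_0$, independent of $T$, such that the following holds for $q\geq q_0$ and every $M$-Lipschitz function $e$. If $(u_q,R_q)$ has the properties above, then there is a pair $(u_{q+1},R_{q+1})$ with the same properties at level $q+1$, and
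\begin{equation}\label{inc}
\|u_{q+1}-u_q\|_{W^{1,p}}\leq2^{-q-2}.
\end{equation}
Moreover, $u_{q+1}(0)$ depends only on $q$, $u_q(0)$ and $e(0)$.
\end{proposition}

We prove this in Section \ref{s:proof}, after deducing the main results.

\begin{proof}[Proof of Theorem \ref{thm}]
Regard $v_0$ as an expansion with a single piece at scale $1$, and put $M_0=\|v_0\|_{W^{1,p}}+\cV(v_0)+2$. Take $q_1\geq q_0$ large, with $2^{-q_1}\leq\varepsilon/2$. With $S=\omega_{s_{q_1}}*\cA(Dv_0)$ define
\[
u_{q_1}=v_0+t\,\PP\dv(S-v_0\otimes v_0),\qquad R_{q_1}=v_0\otimes v_0-u_{q_1}\otimes u_{q_1}+S_{q_1}-S,
\]
each with a single piece at scale $1$. Then \eqref{rey} holds. As $t\to0$ we have $u_{q_1}\to v_0$ and $R_{q_1}\to0$ in every $C^j$. Also $U_q\ell_q^\vt\to\infty$, because $\vt<\zeta$.

Put $e_0=\|v_0\|_{L^2}^2+2q_1^3E_{q_1}$. If $q_1$ is large and then $T$ is small, \eqref{H1}--\eqref{H3} hold for every $M$-Lipschitz $e$ with $e(0)=e_0$, and $\|u_{q_1}-v_0\|_{W^{1,p}}\leq\varepsilon/2$.

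Now iterate Proposition \ref{prop}. By \eqref{inc}, $u_q$ converges in $C([0,T];W^{1,p})$ to a field $u$ within distance $\varepsilon$ of $v_0$. The convergence also holds in $C([0,T];L^2)$, since $p>\frac{2d}{d+2}$. Moreover $R_q\to0$ and $S_q\to\cA(Du)$ in $L^1((0,T)\times\T^d)$. Thus $u$ is a weak solution, and \eqref{H3} gives $\|u(t)\|_{L^2}^2=e(t)$. The value $u_0:=u(0)$ is the same for all profiles $e$, and $\|u_0\|_{L^2}^2=e_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $v_0\in L^2_\sigma$ be smooth and let $\varepsilon\leq1$. Since $p>r$, the number
\[
D_0=\sup\Big\{\int\cA(Dv):Dv\ :\ \|v-v_0\|_{W^{1,p}}\leq1\Big\}
\]
is finite. Apply Theorem \ref{thm} with $M=2D_0+2$ and $e(t)=\|u_0\|_{L^2}^2-\kappa t$, for $\kappa\in[M-1,M]$. Different values of $\kappa$ give different solutions with the same datum. For each of them, the right side of \eqref{ei} exceeds the left side by at least $t-t'$. Since $v_0$ and $\varepsilon$ are arbitrary, the data $u_0$ are dense in $L^2_\sigma$.

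For $r>\frac{2d}{d+2}$, the main theorem of \cite{LSS} gives a global Leray--Hopf solution for every datum in $L^2_\sigma$, whenever $\cA$ is the gradient of a convex $C^1$ potential with $r$-growth and $r$-coercivity. This is the case for \eqref{law}. We continue $u$ by such a solution with datum $u(T)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop}}\label{s:proof}
After fixing the parameters, we replace the stress by one that is carried by finitely many segments (Section \ref{s:dec}). We then send jets along these segments (Section \ref{s:w}). The velocity and the energy are estimated in Sections \ref{s:est} and \ref{s:en}, and the new stress is treated in Sections \ref{s:R} and \ref{s:Rest}. Throughout, $q$ is large.

\subsubsection{Choice of parameters}\label{s:par}
We have $k>d+1$ by \eqref{ka}, $d+\vt<\vt/\eta$ by \eqref{theta}, and $\eta<\frac13$. So we can fix $\sigma\in(0,1)$ with
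\begin{equation}\label{sig}
d+1+(d+3)\sigma\leq k,\qquad (1+\sigma)(d+\vt)+\sigma\leq\vt/\eta,\qquad 3(1+\sigma)<1/\eta .
\end{equation}
Put $\epsilon_0=(\beta-\eta)/2$ and fix $n$ with $a(\epsilon_0(n-1)-d-1)\geq2$.

We drop the index $q$ from $\Gamma,E,U,\ell,\tau,N$, and use the blocks of Section \ref{s:jet} with
\[
G=\lfloor\Gamma^{1+\sigma}\rfloor_2,\qquad \delta=\ell_{q+1},\qquad L=G^2\delta .
\]
We also put $U_+=U_{q+1}=\Gamma^kU$ and $\mu=GU_+$. The definitions give $\ell/\delta\simeq\Gamma^{1/\eta}$ and
\begin{equation}\label{rel}
E\simeq\Gamma^{1+2\sigma}U^2\ell^d\simeq U_+^2A^{-2},\qquad
\frac{E\tau(s)}s\simeq U\ell^d\Big(\frac s\ell\Big)^\vt,\qquad
U_+\delta^\vt\simeq\Gamma^{(\zeta-\vt)/\eta}U\ell^\vt .
\end{equation}
In particular $\tau_{q+1}(s)\leq\tau(s)$ and $\mu\tau_{q+1}(s)\lesssim s(s/\delta)^\vt$. The three conditions in \eqref{sig} give, respectively,
\begin{equation}\label{rel2}
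G^{d-1}N(s)s\lesssim\mu\tau(s),\qquad N_{q+1}(s)\gtrsim\Gamma^\sigma G^{d+\vt}N(s),\qquad GL/\ell\to0 .
\end{equation}
From \eqref{star} and \eqref{H1} we also get
\begin{equation}\label{usup}
\|u_q^*\|_{L^\infty}\preceq\Gamma^\sigma U .
\end{equation}

\begin{remark}
The three inequalities in \eqref{rel2} have simple meanings. The first says that a jet of speed $\mu$ can sweep $G^{d-1}$ segments in each of $N(s)$ cubes within one time step. The second allows the part of the stress missed by the segments to fill these cubes at scale $s/G$. The third says that a jet is much shorter than the spacing of the segments.
\end{remark}

\subsubsection{Decomposition of the stress}\label{s:dec}
We merge all pieces of $R_q$ with $s\geq s_q$ into one piece at scale $s_q$. This does not increase the majorant, and it keeps the sparsity at most $1$ by \eqref{full}. Let $\Sigma$ be the set of scales in $[\ell,s_q]$. For $s\in\Sigma$ we write $h=s/G$, so that $h\geq L$.

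Let $\Lambda$ consist of the vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$, $i<j$. Then $\sum_{\xi\in\Lambda}\xi\otimes\xi=d\,\Id$, and there are linear forms $\gamma_\xi$ with $F=\sum_{\xi\in\Lambda}\gamma_\xi(F)\xi\otimes\xi$ for all symmetric $F$.

Fix $s\in\Sigma$. Let $\sum_Q\chi_Q^2=1$ be a smooth partition of unity indexed by the dyadic cubes $Q$ of side $s$, with $\chi_Q\geq0$, $\supp\chi_Q\subset2Q$ and $|\nabla\chi_Q|\lesssim s^{-1}$. Put
\[
\varrho_Q(t)=C_0\sup_{2Q}\big(|R_q^{[s]}|+s|\nabla R_q^{[s]}|\big),\qquad
b_{Q,\xi}=\chi_Q^2\big(\varrho_Q+\gamma_\xi(R_q^{[s]})\big).
\]
The constant $C_0$ is chosen so that $|\gamma_\xi(R_q^{[s]})|\leq\varrho_Q/2$ on $2Q$. The sum $\sum_{Q,\xi}b_{Q,\xi}\,\xi\otimes\xi$ differs from $R_q^{[s]}$ by a scalar function times $\Id$. By \eqref{star} and \eqref{H1},
\begin{equation}\label{mass}
|\nabla b_{Q,\xi}|\lesssim\varrho_Q/s,\qquad \sum_Qs^d\varrho_Q\lesssim E .
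\end{equation}

Let $x_Q$ be the centre of $Q$. In the hyperplane $x_Q+\xi^\perp$ take the cubic lattice of mesh $h$ through $x_Q$. For each lattice point $y$ with $|y-x_Q|\leq ds$, call $\{y+z\xi:|z|\leq ds\}$ a \emph{segment} of $(Q,\xi)$. There are $\lesssim G^{d-1}$ of them, and their ends lie outside $2Q$.

Fix $0\leq\rho\in C_c^\infty((-1,1))$ with $\sum_{i\in\Z}\rho(\cdot-i)=1$. Let $\rho_{h,\xi}(x)=h^{-d}\prod_i\rho(x_i/h)$, in orthonormal coordinates along $\xi$ and the lattice axes. For $b$ supported in $2Q$ define
\[
\Pi b(x)=h^{d-1}\sum_y\int b(y+z\xi)\,\rho_{h,\xi}(x-y-z\xi)\,dz .
\]
The sum and the integral may be extended to the whole lattice and the whole line. The weights then have total mass one for every $x$. Hence
\begin{equation}\label{Pi}
(b-\Pi b)^*_{h,1}\lesssim h\|\nabla b\|_{L^\infty},\qquad (\Pi b)^*_{h,j}\lesssim\|b\|_{L^\infty},\qquad \partial_\xi\Pi b=\Pi\partial_\xi b ,
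\end{equation}
where the last identity follows by integrating by parts in $z$. Define
\[
R_{res}=\sum_{s\in\Sigma}\sum_{Q,\xi}(b_{Q,\xi}-\Pi b_{Q,\xi})\,\xi\otimes\xi,\qquad f_s=\sum_{Q,\xi}(\Pi\partial_\xi b_{Q,\xi})\,\xi .
\]
Then
\begin{equation}\label{split}
\PP\dv R_q=\PP\dv R_{res}+\PP\sum_{s\in\Sigma}f_s .
\end{equation}

\subsubsection{Construction of $u_{q+1}$}\label{s:w}
For each $s\in\Sigma$ one jet will reproduce the force $f_s$ with a delay of one time step.

\emph{The itinerary.} Let $I=[i\tau(s),(i+1)\tau(s))\subset[0,T]$, and let $I^+$ be the next interval of the same length. Put
\[
M_Q=\int_I\varrho_Q\,dt,\qquad \bar b_{Q,\xi}=\int_Ib_{Q,\xi}\,dt,\qquad m_Q=\lceil\mu h^{d-1}M_Q/E\rceil .
\]
For every $Q$ with $M_Q>0$ and every $\xi$, list each segment of $(Q,\xi)$ exactly $m_Q$ times. By sparsity there are $\lesssim N(s)$ such cubes. By \eqref{mass} and \eqref{rel2}, the total length of the list is at most
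\[
C\sum_Qm_QG^{d-1}s\lesssim\frac\mu E\sum_Qs^dM_Q+G^{d-1}N(s)s\lesssim\mu\tau(s).
\]
Write this bound as $C_1\mu\tau(s)$.

Choose smooth $\tau(\ell)$-periodic functions $\theta_s(t)\geq0$, $s\in\Sigma$, with pairwise disjoint supports, such that $\theta_s^2$ has mean $1$, $\theta_s^2\lesssim q^2$ and $|\dot\theta_s|\preceq1/\tau(\ell)$. Note that $\tau(s)$ is a multiple of $\tau(\ell)$. During $I^+$ a point $X_s(t)$ runs through the listed segments, one after another, with speed $C_1\mu\theta_s^2$. It jumps from the end of each segment to the start of the next, and it has time to finish the list. While it is on a segment of $(Q,\xi)$, set
\[
\xi_s=\xi,\qquad P_s=h^{d-1}m_Q^{-1}\,\bar b_{Q,\xi}(X_s),\qquad \alpha_s=(C_1\mu P_s)^{1/2}\theta_s .
\]
Set $P_s=\alpha_s=0$ after the list is finished, and on $[0,\tau(s))$. Everything is then restricted to $[0,T]$.

On $2Q$ the function $\bar b_{Q,\xi}$ is $\chi_Q^2$ times a function comparable to $M_Q$ with gradient $\lesssim M_Q/s$. So $P_s$ and $\alpha_s$ are Lipschitz and vanish near the jumps. Using $\mu\tau(\ell)\gtrsim\ell$, we find
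\begin{equation}\label{amp}
P_s\lesssim E/\mu,\qquad |\dot P_s|\preceq E/s,\qquad \alpha_s^2\lesssim q^2E,\qquad |\dot\alpha_s|\preceq E^{1/2}\mu/\ell .
\end{equation}
At each time at most one $\alpha_s$ is nonzero. Put $g_s=\dot P_s\,\rho_{h,\xi_s}(x-X_s)\,\xi_s$. On each segment we change variables from $t$ to $z$. Summing over the list gives, whenever $I^+\subset[0,T]$,
\begin{equation}\label{cancel}
\int_{I^+}g_s\,dt=\sum_{Q,\xi}(\Pi\partial_\xi\bar b_{Q,\xi})\,\xi=\int_If_s\,dt .
\end{equation}

\emph{The stationary block.} Consider all segments, for all $s$, $Q$ and $\xi$. The union of their $CL$-neighbourhoods has measure $\lesssim\sum_{s\in\Sigma}(GL/s)^{d-1}$, which tends to zero by \eqref{rel2}. We may therefore translate the fields of Lemma \ref{fill} to a position, depending only on $q$, where they never meet a jet. Define $\alpha_0\geq0$ by
\[
\alpha_0^2=e-\|u_q\|_{L^2}^2-2(q+1)^3E_{q+1}-\sum_{s\in\Sigma}\alpha_s^2 .
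\]
By \eqref{H3} and \eqref{amp} the right side lies in $[E,3q^3E]$. Equation \eqref{rey} gives
\[
\frac d{dt}\|u_q\|_{L^2}^2=2\int(R_q-S_q):\nabla u_q .
\]
The term with $R_q$ is $\preceq E\Gamma^\sigma U/\ell$ by \eqref{usup}. The term with $S_q$ is $\lesssim\|\nabla u_q\|_{L^r}^r\lesssim1$ by H\"older's inequality and \eqref{H2}. Since $E\mu/\ell\geq1$ and $|\dot e|\leq M$, we obtain
\begin{equation}\label{amp0}
\alpha_0^2\preceq E,\qquad |\dot\alpha_0|\preceq E^{1/2}\mu/\ell .
\end{equation}

\emph{The perturbation.} Define
\begin{align*}
w^{(p)}&=\sum_{s\in\Sigma}\alpha_s\varphi_{\xi_s}(x-X_s)\xi_s+\alpha_0V,&
\Omega&=\sum_{s\in\Sigma}\alpha_s\Omega_{\xi_s}(x-X_s)+\alpha_0\Omega_0,\\
w^{(c)}&=\dv\Omega-w^{(p)},&
w^{(m)}&=\PP\sum_{s\in\Sigma}P_s\varphi_{\xi_s}^2(x-X_s)\xi_s,\\
w^{(t)}&=\sum_{s\in\Sigma}\PP\Theta_s,&
\Theta_s&=\int_0^t(f_s-g_s)\,dt'.
\end{align*}
We set $w=w^{(p)}+w^{(c)}+w^{(m)}+w^{(t)}$ and $u_{q+1}=u_q+w$. Since $\Omega$ is skew-symmetric, $w$ takes values in $L^2_\sigma$. It is Lipschitz in time with values in every $C^j$. At $t=0$ we have $w=\alpha_0(0)\dv\Omega_0$ and all $\alpha_s$, $s\in\Sigma$, vanish. This proves the last assertion of the proposition.

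\subsubsection{Estimates of $w$}\label{s:est}
Call a $(q+1)$-expansion \emph{thin} if its sparsity is $\preceq\Gamma^{-\sigma}$. A sum of $\preceq1$ thin expansions is thin, and a thin expansion has sparsity at most $1$. By \eqref{rel2} and $\tau_{q+1}\leq\tau$, the given expansion of $u_q$ is thin.

\begin{lemma}\label{sparse}
Let $s\in\Sigma$.
\begin{enumerate}
\item[(i)] Let $Z_s$ be the set of points within time $2\tau(s)$ and distance $Cs$ of $\{R_q^{[s]}\neq0\}$. Then $Z_s$ is $(q+1,h,C'\Gamma^{-\sigma})$-sparse.
\item[(ii)] The set of $(t,x)$ with $P_s(t)\neq0$ and $x$ in the tube around $X_s(t)$ is $(q+1,\delta,\kappa)$-sparse with $\kappa\preceq\Gamma^{-\sigma}$. The same holds for a tube at rest.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a scale $s'$ and a time interval of length $\tau_{q+1}(s')$.

(i) If $s'\geq s$, then $CN(s')$ balls of radius $s'$ suffice. If $h\leq s'<s$, then $CN(s)$ balls of radius $s$ suffice. These can be covered by
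\[
CN(s)(s/s')^d\lesssim G^{d+\vt}N(s')
\]
balls of radius $s'$. In both cases the claim follows from \eqref{rel2}.

(ii) The set lies in $Z_s$, which settles the case $s'\geq s$. Let $\delta\leq s'<s$. The distance travelled along the segments is $\preceq\mu\tau_{q+1}(s')\lesssim s'(s'/\delta)^\vt$. Each segment is longer than $s'$, so $\preceq(s'/\delta)^\vt$ segments are visited. A tube moving a distance $\lambda$ along its axis is covered by $\lesssim\lambda/s'+G^2$ balls of radius $s'$. The total is
\[
\preceq G^2(s'/\delta)^\vt\simeq\Gamma^{-\sigma}N_{q+1}(s').
\]
A tube at rest needs $\lesssim G^2$ balls.
\end{proof}

We regard $w^{(p)}$ and $w^{(c)}$ as single pieces at scale $\delta$. We expand $w^{(m)}$ by Lemma \ref{mult}(i) starting from scale $\delta$, and $\PP\Theta_s$ starting from scale $h$. By \eqref{tube}, \eqref{jet}, Lemma \ref{fill}, \eqref{rel}, \eqref{amp} and \eqref{amp0},
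\begin{equation}\label{fast}
\|\Phi\|_{L^\infty}\preceq U_+,\qquad \|\Phi\|_{L^1}\preceq E/U_+,\qquad \|\Phi\|_{\cM}\preceq U_+\delta^\vt
\end{equation}
for each of $\Phi=w^{(p)*}$, $Gw^{(c)*}$ and $Gw^{(m)*}$. For the last one we used $P_s\varphi_{\xi_s}^2=\Ot(EA^2/\mu)=\Ot(U_+/G)$.

For $t\in I^+$, the identity \eqref{cancel} removes all earlier contributions to $\Theta_s$. What remains is the integral of $f_s$ over $I\cup(I^+\cap[0,t])$ minus the integral of $g_s$ over $I^+\cap[0,t]$. The latter is a part of the sum in \eqref{cancel}, and is estimated in the same way as the whole sum. Thus $\Theta_s$ is supported in $Z_s$, and \eqref{mass} and \eqref{Pi} give
\[
(\Theta_s)^*_{h,n+1}\lesssim s^{-1}\sum_Q\mathbf 1_{CQ}\int_{I\cup(I^+\cap[0,t])}\varrho_Q\,dt'.
\]
The same bound holds on the first time step, with $I=\emptyset$. By Lemma \ref{mult}(i), \eqref{mass} and \eqref{rel},
\begin{equation}\label{slow}
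\|(\PP\Theta_s)^*\|_{(s)}\preceq E\tau(s)/s\simeq U\ell^d(s/\ell)^\vt .
\end{equation}
Since $s\geq\ell$ and $2\vt<d$, \eqref{dual} yields
\begin{equation}\label{slow2}
\|w^{(t)*}\|_{\cM}\preceq U\ell^\vt,\qquad \|w^{(t)*}\|_{L^\infty}\preceq U .
\end{equation}

All these expansions are thin by Lemma \ref{sparse}, and hence so is that of $u_{q+1}$. Moreover
\[
\|u_{q+1}^*\|_{\cM}\preceq\Gamma^\sigma U\ell^\vt+U_+\delta^\vt .
\]
By \eqref{rel} and $\vt<\zeta$, this gives the first bound in \eqref{H1} at level $q+1$.

Now let $s$ be any scale in $[\delta,1]$, and put $\Phi_s=(w^{[s]})^*_{s,n}$ and $\bar s=\min\{s,s_q\}$. The field $\PP\Theta_{s'}$ contributes to $w^{[s]}$ only if $s'\leq G\bar s$. So \eqref{fast}, \eqref{slow}, \eqref{asy} and sparsity give
\begin{equation}\label{piece}
\|\Phi_s\|_{L^1}\leq\ell^{o(1)}U\ell^{d-\vt}\bar s^{\,\vt},\qquad |\{\Phi_s\neq0\}|\leq\ell^{o(1)}(\bar s/s_q)^{d+\vt},
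\end{equation}
with $o(1)$ uniform in $s$. By \eqref{star} we have $\|\Phi_s\|_{L^p}\lesssim s^{d/p-d}\|\Phi_s\|_{L^1}$. Therefore
\[
\|w^{[s]}\|_{W^{1,p}}\leq\ell^{o(1)}U\ell^{d-\vt}s^{\vt-1-d+d/p}\leq\ell^{o(1)}\big(\ell^{d/p-1-\zeta}+\ell^{d-\vt-\zeta}\big).
\]
Both exponents are positive, because $p<d/(1+\zeta)$ and $\vt<\zeta<d/2$. Summing over the scales proves \eqref{inc}.

Next, H\"older's inequality and \eqref{piece} give
\[
s^{-a}\int\Phi_s^a\leq\ell^{o(1)}\big(U\ell^{d-\vt}s_q^{\vt-1}\big)^a(\bar s/s_q)^{d+\vt-(d+1)a}.
\]
Here $U\ell^{d-\vt}s_q^{\vt-1}=\ell^{d-\zeta-(d+1)\beta+o(1)}$. By \eqref{theta}, the right side is at most $\ell^c\bar s$ for some $c>0$. Hence
\begin{equation}\label{visc}
\cV(w)\preceq\ell^c,\qquad \int|\nabla w|^a\preceq\ell^cs_q .
\end{equation}
Together with \eqref{inc}, this proves \eqref{H2} at level $q+1$.

\subsubsection{Proof of \eqref{H3}}\label{s:en}
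Put
\[
R_{quad}=u_{q+1}\otimes u_{q+1}-u_q\otimes u_q-w^{(p)}\otimes w^{(p)} .
\]
We expand a product $f\otimes g$ by assigning $f^{[s]}\otimes g^{[s']}$ to the scale $\min\{s,s'\}$. The piece at scale $s$ is then supported in $\{f^{[s]}\neq0\}\cup\{g^{[s]}\neq0\}$, and the majorant is $\lesssim f^*g^*$. So $R_{quad}$ has a thin expansion. With $\Phi=u_q^*+w^{(t)*}$ and $\Psi=w^{(p)*}+w^{(c)*}+w^{(m)*}$ we have
\[
R_{quad}^*\lesssim\Phi\,w^{(t)*}+\Phi\Psi+\Psi\,(w^{(c)*}+w^{(m)*}).
\]
By \eqref{dual}, \eqref{H1}, \eqref{slow}, \eqref{slow2} and \eqref{rel},
\[
\int\Phi\,w^{(t)*}\preceq\sum_{s\in\Sigma}s^{-\vt}\cdot\Gamma^\sigma U\ell^\vt\cdot U\ell^d(s/\ell)^\vt\preceq\Gamma^\sigma U^2\ell^d\simeq E/G .
\]
By \eqref{usup}, \eqref{slow2} and \eqref{fast}, the integrals of the other two terms are $\preceq\Gamma^\sigma UE/U_+\leq E/G$ and $\preceq U_+\cdot E/(GU_+)$. Thus
\begin{equation}\label{quad}
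\|R_{quad}^*\|_{L^1}\preceq E/G\simeq\Gamma^{-\sigma}E_{q+1}.
\end{equation}

At each time the nonzero summands of $w^{(p)}$ have disjoint supports, so $\|w^{(p)}\|_{L^2}^2=\alpha_0^2+\sum_{s\in\Sigma}\alpha_s^2$. The definition of $\alpha_0$ gives
\[
e-\|u_{q+1}\|_{L^2}^2=2(q+1)^3E_{q+1}-\int\operatorname{tr}R_{quad}.
\]
By \eqref{quad}, this proves \eqref{H3} at level $q+1$.

\subsubsection{Construction of the Reynolds stress}\label{s:R}
Apply \eqref{mom} to each jet and Lemma \ref{fill} to the stationary block. Using the disjointness of the supports again, we get
\[
\partial_tw+\PP\dv(w^{(p)}\otimes w^{(p)})=\PP\dv(R_{lin}+R_{osc})+\PP\sum_{s\in\Sigma}f_s,
\]
where
\[
R_{lin}=\cR\dv(\partial_t\Omega+\alpha_0^2Y),\qquad
R_{osc}=\sum_{s\in\Sigma}\dot P_s\,\cR\big((\varphi_{\xi_s}^2-\rho_{h,\xi_s})(x-X_s)\,\xi_s\big).
\]
In view of \eqref{split}, equation \eqref{rey} holds at level $q+1$ with the symmetric stress
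\[
R_{q+1}=R_{res}-R_{lin}-R_{osc}-R_{quad}+(S_{q+1}-S_q).
\]
On the null set of times where a derivative fails to exist, we set all its pieces to zero.

\subsubsection{Estimate of $R_{q+1}$}\label{s:Rest}
We show that each term has a thin expansion whose majorant has $L^1$ norm $\preceq E/G$. For $R_{quad}$ this was done in Section \ref{s:en}.

In $R_{res}$ we assign the summand with index $s$ to the scale $h$. It is supported in $Z_s$. By \eqref{mass} and \eqref{Pi}, its majorant is $\lesssim G^{-1}\sum_Q\varrho_Q\mathbf 1_{CQ}$, which has integral $\lesssim E/G$.

For $R_{lin}$ we use \eqref{jet}, \eqref{amp}, \eqref{amp0}, Lemma \ref{fill} and $L\leq\ell$. They show that $\partial_t\Omega+\alpha_0^2Y$ is a sum of $\preceq1$ terms $\Ot(B)$, with
\[
B\preceq E^{1/2}A\,\delta\mu/L+EA^2G^{-2}\lesssim U_+^2/G .
\]
The claim follows from \eqref{tube}, \eqref{rel} and Lemmas \ref{mult}(i) and \ref{sparse}(ii).

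For $R_{osc}$, Lemmas \ref{mult}(ii) and \ref{sparse}(ii) give a thin expansion with
\[
\|R_{osc}^*\|_{L^1}\preceq\sum_{s\in\Sigma}|\dot P_s|\,h\preceq E/G .
\]

Finally we regard $S_{q+1}-S_q$ as a single piece at scale $s_{q+1}$. It is thin by \eqref{full}. Write
\[
S_{q+1}-S_q=\omega_{s_{q+1}}*\big(\cA(Du_{q+1})-\cA(Du_q)\big)+K*\cA(Du_q),\qquad K=\omega_{s_{q+1}}-\omega_{s_q}.
\]
The majorant of the first term has integral $\lesssim\int|\nabla w|^a$. Since $\int K=0$, the majorant of the second term at $x$ is at most
\[
\int K^*_{s_{q+1},1}(y)\,\big|\cA(Du_q)(x-y)-\cA(Du_q)(x)\big|\,dy .
\]
The kernel here has integral $\lesssim1$ and is supported in $B(0,2s_q)$. Lemma \ref{reg} applies to $u_q$ by \eqref{H2} and \eqref{usup}. Together with \eqref{visc} it gives
\[
\|(S_{q+1}-S_q)^*\|_{L^1}\preceq s_q\ell^{-\epsilon_0}\simeq\ell^{\eta+\epsilon_0}\leq E/G .
\]

We may replace every piece by its symmetric part. Thus $R_{q+1}$ has a thin expansion with $\|R_{q+1}^*\|_{L^1}\preceq\Gamma^{-\sigma}E_{q+1}$. For large $q$ this gives the second bound in \eqref{H1} at level $q+1$. The proof of Proposition \ref{prop} is complete. \qed

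\appendix
\section{Some technical tools}\label{s:app}

\subsection{Fourier multipliers}

\begin{lemma}\label{mult}
\begin{enumerate}
\item[(i)] Let $\mathcal T$ be $\PP$ or $\cR\dv$, let $h$ be a scale, and let $f$ be smooth. Then $\mathcal Tf=\sum_{s\geq h}f^{[s]}$, where $f^{[s]}$ is supported in the $Cs$-neighbourhood of $\supp f$ and
\[
(f^{[s]})^*_{s,j}(x)\lesssim s^{-d}\int_{B(x,Cs)}f^*_{h,j+1}.
\]
In particular, each of the norms $L^1$, $L^\infty$, $\cM$ and $\|\cdot\|_{(s')}$ of the left side is bounded by a constant times the same norm of $f^*_{h,j+1}$.
\item[(ii)] Let $\delta$ and $h\geq L$ be scales. Then $\cR((\varphi_\xi^2-\rho_{h,\xi})\xi)=\sum_{s\geq\delta}f^{[s]}$, where $f^{[s]}$ is supported in the $Cs$-neighbourhood of $\supp\varphi_\xi$ and $\|(f^{[s]})^*_{s,1}\|_{L^1}\lesssim h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The symbol of $\mathcal T$ is smooth away from the origin and homogeneous of degree $0$. By Poisson summation (see \cite[Chapter VII]{SW}), its periodic kernel $K$ is smooth away from $\Z^d$. Near $0$ it is the sum of a smooth function, a multiple of the Dirac mass, and a principal value kernel of degree $-d$ with mean zero on spheres.

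Let $\chi$ be a smooth radial function which equals $1$ on $B(0,\frac14)$ and is supported in $B(0,\frac12)$. Put $\chi_s=\chi(\cdot/s)$ for $s<1$ and $\chi_1=1$. Then
\[
K=\chi_hK+\sum_{s>h}K_s,\qquad K_s=(\chi_s-\chi_{s/2})K,
\]
and $|\nabla^iK_s|\lesssim s^{-d-i}$. This gives the claim for $f^{[s]}=K_s*f$, $s>h$. The cancellation on spheres gives $|(\chi_hK)*f|\lesssim f^*_{Ch,1}$. We apply this to the derivatives of $f$ and use \eqref{star} to treat $f^{[h]}=(\chi_hK)*f$. The last assertion holds because the norms are monotone and invariant under translations.

(ii) The kernel $K$ of $\cR$ satisfies $|\nabla^iK|\lesssim|x|^{1-d-i}$ near $0$. Hence $\|\chi_sK\|_{L^1}\lesssim s$ and $|\nabla^iK_s|\lesssim s^{1-d-i}$. We use the following pieces:
\begin{itemize}
\item $(\chi_\delta K)*(\varphi_\xi^2\xi)$ at scale $\delta$, and $K_s*(\varphi_\xi^2\xi)$ at the scales $\delta<s\leq h$;
\item $-(\chi_hK)*(\rho_{h,\xi}\xi)$ at scale $h$;
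\item $K_s*((\varphi_\xi^2-\rho_{h,\xi})\xi)$ at the scales $s>h$.
\end{itemize}
Pieces of the first two kinds have majorants with integral $\lesssim s\leq h$. For the third kind, note that $\varphi_\xi^2$ and $\rho_{h,\xi}$ are probability densities supported in $B(0,Ch)$. By the mean value theorem, the $i$-th derivatives of the piece are $\lesssim hs^{-d-i}$. It is supported in $B(0,Cs)$, and the claim follows.
\end{proof}

\subsection{Control of $\cA$}
H\"older continuity alone would give $\cA(Du)$ only $a$ derivatives. We need almost one derivative in $L^1$. The gain is related to the absolute continuity of roots of smooth functions studied by Ghisi and Gobbino \cite{GG}. We prove the version needed here directly.

\begin{lemma}\label{var}
Assume \eqref{Abd} with $0<a<1$. Let $F$ and $H$ be matrix-valued polynomials of degree at most $n$ on a compact interval, and let $\lambda=\sup|H|$. Then the total variation of $\cA(F+H)-\cA(F)$ is $\lesssim\lambda^a$, with a constant independent of $F$, $H$ and the interval.
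\end{lemma}

\begin{proof}
Each entry of $F$ has at most $n$ intervals of monotonicity. So for every nonincreasing function $\phi\geq0$,
\begin{equation}\label{ind}
\int\phi(|F|)|F'|\leq\sum_{i,j}\int\phi(|F_{ij}|)|F_{ij}'|\lesssim\int_0^\infty\phi .
\end{equation}
The same holds for $F+H$, and $\int|H'|\lesssim\lambda$.

The function $\cA(F+H)-\cA(F)$ is continuous and $C^1$ outside a finite set. Where $|F|\leq2\lambda$, its derivative is bounded by a constant times
\[
|F+H|^{a-1}|(F+H)'|+|F|^{a-1}|F'|,
\]
with a term omitted if the polynomial in it vanishes identically. Here we apply \eqref{ind} with $\phi(z)=z^{a-1}\mathbf 1_{z\leq3\lambda}$. Where $|F|>2\lambda$, the derivative is bounded by a constant times
\[
\lambda^{a-1}|H'|+\lambda|F|^{a-2}|F'|.
\]
Here we apply \eqref{ind} with $\phi(z)=\max\{z,\lambda\}^{a-2}$. Both contributions are $\lesssim\lambda^a$.
\end{proof}

\begin{lemma}\label{reg}
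Let $\epsilon_0$ and $n$ be as in Section \ref{s:par}, and let $\ell=\ell_q$ with $q$ large. Suppose that $u$ has a $q$-expansion with $\|u^*\|_{L^\infty}\leq\ell^{-d}$ and $\cV(u)\leq M_0$. Then
\[
\sup_{|y|\leq2s_q}\|\cA(Du)(\cdot+y)-\cA(Du)\|_{L^1}\lesssim s_q\ell^{-\epsilon_0}.
\]
\end{lemma}

\begin{proof}
It suffices to consider translations by $ye_i$ with $y\in\R$, $|y|\leq2s_q$. For each scale $s$ put
\[
F=\sum_{s'>s}Du^{[s']},\qquad H=Du^{[s]},\qquad \Delta_s=\cA(F+H)-\cA(F).
\]
Then $\cA(Du)=\sum_s\Delta_s$. Let $\Psi_s=\big(s^{-1}(u^{[s]})^*_{s,n}\big)^a$ and $\kappa=\ell^{\epsilon_0}s$. We claim that
\begin{equation}\label{trans}
\|\Delta_s(\cdot+ye_i)-\Delta_s\|_{L^1}\lesssim\frac{|y|}\kappa\int\Psi_s+\ell^2 .
\end{equation}
If $|y|\geq\kappa$, this follows from $|\Delta_s|\lesssim\Psi_s$.

Let $|y|<\kappa$ and fix $x$. On the interval $x+[-2\kappa,2\kappa]e_i$ replace $F$ and $H$ by their Taylor polynomials of degree $n-2$ at $x$. The errors are
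\[
\lesssim\kappa^{n-1}s^{-n}\ell^{-d}\leq\ell^{\epsilon_0(n-1)-d-1}\leq\ell^{2/a}.
\]
So $\Delta_s$ changes by $\lesssim\ell^2$. By Lemma \ref{var}, the modified function has variation $\lesssim\Psi_s(x)+\ell^2$. Hence
\[
\int_{-\kappa}^\kappa|\Delta_s(x+(z+y)e_i)-\Delta_s(x+ze_i)|\,dz\lesssim|y|\Psi_s(x)+\kappa\ell^2 .
\]
Integrating in $x$ and dividing by $2\kappa$ proves \eqref{trans}. Summing over $s$ gives the bound $Cs_q\ell^{-\epsilon_0}\cV(u)+Cq^2\ell^2$, and $q^2\ell^2\leq s_q$.
\end{proof}

\end{document}
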